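# Optimal Approximation of Submodular and $k$-Submodular Functions under Matroid and Knapsack Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wang proved a $1/2$-approximation for budgeted monotone $k$-submodular maximization and asked whether $1/2$ can be beaten for small $k$, even under a cardinality constraint. We show that the optimal ratio is exactly $\min\{1-1/\mathrm e,\;k/(2k-1)\}$ for every $k$. It is attained under a matroid together with any fixed number of budgets. We also determine the optimal ratio for every $k\ge2$ when monotonicity is dropped and only $f(\mathbf 0)\ge0$ is assumed. For $k=1$, the classical problem of maximizing a nonnegative submodular function over a matroid, we prove that polynomial-time algorithms reach the information-theoretic limit. All algorithms lose an arbitrarily small $\varepsilon$.

## 1. Results

Let $|V|=n$. A *labeling* is a vector $s\in\{0,\dots,k\}^V$, and its *support* is $\{e:s_e\ne0\}$. Let $\Delta_{e,j}f(s)$ be the gain from giving label $j\in[k]$ to an unlabeled element $e$. By [21], $f$ is $k$-submodular if and only if

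- $\Delta_{e,j}f(s)$ does not increase when further elements are labeled, and
- $\Delta_{e,i}f(s)+\Delta_{e,j}f(s)\ge0$ for $i\neq j$.

It is *monotone* if all marginals are nonnegative. The case $k=1$ is ordinary submodularity.

Throughout, $f$ is given by a value oracle and $f(\mathbf 0)\ge0$. A labeling is *feasible* if its support is independent in a given matroid and satisfies a fixed number $d\ge 0$ of knapsack constraints. A class of functions has **threshold** $\alpha$ if, for every fixed $\varepsilon>0$:

- a randomized polynomial-time algorithm finds a feasible labeling of expected value at least $(\alpha-\varepsilon)\mathrm{OPT}$;
- ratio $\alpha+\varepsilon$ requires $2^{\Omega(n)}$ queries, for infinitely many $n$.

**Theorem 1.** For every $k$, monotone $k$-submodular functions have threshold
$$\min\Big\{1-\frac1{\mathrm e},\ \frac{k}{2k-1}\Big\}.$$

Let $\alpha_*=0.5360\ldots$ be the root in $(0,1)$ of $-2\ln(1-\alpha)=1+\alpha$.

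**Theorem 2.** The class of all $k$-submodular functions with $f(\mathbf 0)\ge0$ has threshold
$$\tfrac12\quad(k=2),\qquad \alpha_*\quad(3\le k\le7),\qquad \tfrac{k}{2k-1}\quad(k\ge8).$$
For $k=2$ and $k\ge8$, the nonnegative functions have the same threshold.

In both theorems, the hardness holds already for a cardinality constraint, and hence for a single budget.

**Theorem 3.** Nonnegative submodular functions ($k=1$) have a threshold $\gamma$, and the hardness holds already for partition matroids.

Thus, up to $\varepsilon$, any ratio achievable with subexponentially many queries and unlimited computation is achievable in polynomial time.

### Previous results

| Problem | Best previous ratio | This paper |
|---|---|---|
| Monotone, $k\ge2$ | $1/2$ for cardinality [14], matroid [17] and knapsack [19]; $1/2-\varepsilon$ for several knapsacks [22] | $1-1/\mathrm e$, $3/5$, $4/7,\dots$ for $k=2,3,4,\dots$ |
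| Non-monotone, $k\ge2$, matroid | $0.48$ [20] | $1/2$ for $k=2$; above $1/2$ for $k\ge3$ |
| Non-monotone, $k\ge3$, cardinality or knapsack | $1/2$ [8]; see also [9] | $\min\{\alpha_*,k/(2k-1)\}$ |
| Non-monotone, $k=1$, matroid | $2\sqrt3-3\approx0.464$ [2], after $0.401$ [4] | the optimal ratio $\gamma$ |

Without constraints, $k/(2k-1)$ was known for monotone functions [11] and for non-monotone functions with $k\ge5$ [1]. Chen [7] proved it optimal. The constrained ratios of [1] exceed $1/2$ only when the constraint permits selecting a large constant fraction of $V$. For $k=1$, the best hardness bounds are $8/17$ [10] and $0.4705$ [3], so $0.464\le\gamma\le0.4705$.

### What is not determined

For *nonnegative* functions with $3\le k\le7$, we achieve $\alpha_*$ but do not prove it optimal. We do not compute $\gamma$. For each $\varepsilon$, the algorithm of Theorem 3 uses a finite rational table, independent of the input and its size. We prove that this table exists but do not exhibit it.

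### Method

Given target selection probabilities $y$, we produce a fractional solution and a price for each element. Either the solution is good, or the prices point from $y$ toward the optimum. Online linear optimization then finds a good $y$. This outer loop is the upper-linearization idea of [15], also used in [1–3]. Our contribution is the construction of optimal prices.

For Theorems 1 and 2, we use the hybrid comparison solutions of [21, 11, 22, 19]. We raise the *odds* of all elements proportionally and choose labels by solving a small game. For Theorem 3, we show that if good prices do not exist, one can build a hard instance. This parallels Raghavendra's theorem for constraint satisfaction [16] and uses the smoothing idea behind symmetry gaps [18].

Auxiliary notation is local to each section.

## 2. Prices suffice

Let $x\in\mathbb R_{\ge0}^{V\times[k]}$ have masses $|x|_e=\sum_jx_{e,j}\le1$. The multilinear extension $F(x)$ is the expectation of $f$ when each $e$ independently receives label $j$ with probability $x_{e,j}$.

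The block gradient $\nabla_eF(x)\in\mathbb R^k$ is the expected vector of marginals of $e$. This gives two standard facts [22].

- All second partial derivatives of $F$ are nonpositive. So $\nabla F$ is nonincreasing, and $F$ is concave along nonnegative directions.
- $\nabla_eF(x)\in\mathcal C$. Here $\mathcal C=\mathbb R^k_{\ge0}$ in the monotone case, and otherwise $\mathcal C=\{b:b_i+b_j\ge0\text{ for }i\ne j\}$.

Let $M$ be the largest value of $f$ on labelings with at most one element. In all three theorems, marginals have absolute value at most $nM$. For $k\ge2$ this follows from the two defining properties. For $k=1$ it follows from $0\le f\le nM$.

A class *admits $\alpha$-prices* if, for each fixed $\varepsilon>0$, a randomized polynomial-time routine does the following. Given $f$ and $y\in[0,1]^V$, it returns $x$ with $|x|\le y$ and $w\in\mathbb R^V$ with $\|w\|_\infty\le\mathrm{poly}(n)M$. For every labeling $o$, with support $O$,
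$$\mathbb E F(x)\ \ge\ \alpha f(o)+\mathbb E\langle w,y-\mathbf 1_O\rangle-\varepsilon(M+Z),\tag{1}$$
where $Z$ is the maximum of $F(x')$ over points with $|x'|\le y$ or $|x'|\le\mathbf 1_O$.

**Lemma 4.** If one of our classes admits $\alpha$-prices, it has a polynomial-time $(\alpha-\varepsilon)$-approximation for every fixed $\varepsilon>0$.

*Proof.* It suffices to lose $O_d(\varepsilon)\mathrm{OPT}$. The enumeration and rounding steps are standard [6, 12].

*Enumeration.* Order an optimal labeling greedily and guess its first $L=\lceil d/\varepsilon^5\rceil$ elements with their labels. Smaller optima are found directly. The prefix has nonnegative value. If $L>0$, each later element has marginal at most $\mathrm{OPT}/L$ on the prefix.

Condition $f$ on the prefix, without subtracting its value, and contract the matroid. Delete elements that can no longer be added. Discard exhausted budgets and scale the others to $1$. Finally, delete elements with some cost above $\varepsilon^4$. This removes at most $d/\varepsilon^4$ optimal elements. The remaining optimal labeling $o$ therefore has $f(o)\ge(1-\varepsilon)\mathrm{OPT}$. Also $M\le\mathrm{OPT}$.

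*Finding a fractional point.* Let $P$ be the matroid polytope intersected with the knapsack inequalities. Start at $y_1=0$. In round $r$, obtain $(x_r,w_r)$ from the routine at $y_r$. Take a projected gradient step in $P$ in direction $w_r$.

Online gradient ascent [23] guarantees, for every sequence of prices,
$$\frac1R\sum_{r\le R}\langle w_r,\mathbf 1_O-y_r\rangle\le \mathrm{poly}(n)M/\sqrt R.$$
The projections can be computed to sufficient accuracy in polynomial time. For polynomial $R$, a uniformly random iterate $x$ thus has $|x|\in P$ and
$$\mathbb EF(x)\ge\alpha f(o)-O(\varepsilon)\Big(M+\max_{|x'|\in P}F(x')\Big).$$

*Rounding.* Randomized pipage or swap rounding [5, 6] turns a point of the matroid polytope into an independent set. For every submodular function, the expected value is at least that of independent rounding. In particular, marginals are preserved and pairs of elements are nonpositively correlated.

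Round $(1-\varepsilon)|x|$ this way, and draw labels independently with probabilities $x_{e,j}/|x|_e$. For fixed labels, $f$ is submodular in the support. So the result $s$ satisfies
$$\mathbb Ef(s)\ge F((1-\varepsilon)x)\ge(1-\varepsilon)F(x).$$
Each knapsack load has mean at most $1-\varepsilon$ and variance at most $\varepsilon^4$. Hence $s$ is infeasible with probability at most $d\varepsilon^2$. In that case, return only the prefix.

If the loads sum to $\ell$, then $s$ splits into at most $2\ell+1$ feasible parts. Subadditivity gives $f(s)\le(2\ell+1)\mathrm{OPT}$. By Cauchy–Schwarz, discarding infeasible outcomes loses $O_d(\varepsilon)\mathrm{OPT}$. Applying the same bound to the rounding of any $x'$ gives $\max_{|x'|\in P}F(x')=O_d(\mathrm{OPT})$. ∎

## 3. Prices from a continuous process

In Sections 3–5, either $f$ is monotone or $k\ge2$. Let $A:[0,1]\to(0,1]$ be smooth, nondecreasing and efficiently computable, with $A(0)=1-\alpha$ and $A(1)=1$. Put $B=1-A$. For $t,y\in[0,1]$, put
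$$\nu=(1-y+ty)A'(t).$$

**Lemma 5.** Suppose that for all $t,y\in[0,1]$ and $a\in\mathcal C$ there is a probability vector $p\in\mathbb R^k$ such that
$$\nu a_j+yBb_j\ \le\ \big\langle p,\ Aa+yBb+(1-y)Bb'\big\rangle\tag{2}$$
for all $j\in[k]$ and all $b,b'\in\mathcal C$ with $b,b'\le a$. Then the class admits $\alpha$-prices.

*Proof.* First assume exact gradients and $y_e<1$ for all $e$. Define
$$m_e(t)=\frac{ty_e}{1-y_e+ty_e},\qquad \omega_e(t)=\frac{1-y_e}{(1-y_e+ty_e)^2}.$$
Then $m_e$ rises from $0$ to $y_e$, and
$$m_e'=y_e\omega_e,\qquad 1-m_e=(1-y_e+ty_e)\omega_e,\qquad\int_0^1\omega_e\,dt=1.\tag{3}$$

Start at $x(0)=0$. At time $t$, let $a_e=\nabla_eF(x(t))$, choose $p_e$ by (2), and move with velocity $x_e'=m_e'p_e$. Define
$$\lambda_e(t)=\min_{b'\in\mathcal C,\ b'\le a_e}\langle p_e,Aa_e+Bb'\rangle,\qquad w_e=\int_0^1\omega_e\lambda_e\,dt.$$
Return $x(1)$ and $w$. Note that $|w_e|=O(nM)$.

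Fix $o$. Let $z(t)$ be $x(t)$ with the unused mass $1-m_e$ of each $e\in O$ placed on label $o_e$. Put $b_e=\nabla_eF(z(t))$, so that $b_e\in\mathcal C$ and $b_e\le a_e$. By concavity,
$$F(z)-F(x)\le\sum_{e\in O}(1-m_e)a_{e,o_e}.$$
Using (3), the potential $\Phi=AF(x)+BF(z)$ therefore satisfies
$$\Phi'\ge\sum_e\omega_ey_e\langle p_e,Aa_e+Bb_e\rangle-\sum_{e\in O}\omega_e\big(\nu_ea_{e,o_e}+y_eBb_{e,o_e}\big).$$

An element outside $O$ contributes at least $\omega_ey_e\lambda_e$. For $e\in O$, apply (2) with the $b'$ that attains $\lambda_e$. This shows that $e$ contributes at least $\omega_e(y_e-1)\lambda_e$. Since $\Phi(0)\ge\alpha f(o)$ and $\Phi(1)=F(x(1))$, integration gives
$$F(x(1))\ge\alpha f(o)+\langle w,y-\mathbf 1_O\rangle.$$

*Implementation.* Replace $y$ by $(1-\zeta)y$, with $\zeta$ inverse polynomial. This changes $\langle w,y\rangle$ negligibly and gives $\omega_e\le1/\zeta$. Cut time into $N$ equal intervals. Within one interval, each gradient entry changes by $O(n^2M/(\zeta N))$.

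At the start of an interval, average sampled marginal vectors of $e$ and add $\chi=M/\mathrm{poly}(n,k,1/\varepsilon)$ to every entry. The result $\hat a_e$ lies in $\mathcal C$. With polynomial $N$ and polynomially many samples, Hoeffding's inequality gives $a_e\le\hat a_e\le a_e+2\chi$ at all times, except with arbitrarily small inverse-polynomial probability.

Compute $p_e$ and $\lambda_e$ from $\hat a_e$, and hold them fixed during the interval. Minimizing the violation of (2) is a linear program after dualizing the constraints on $b,b'$. The coefficients $A,B,\nu$ need only accuracy $O(1/N)$.

Since $b_e\le\hat a_e$, the calculation above holds with additional error $\omega_e\cdot O(\chi+nM/N)$ per element. By (3), the total error, including the failure event, can be made at most $\varepsilon M$. ∎

## 4. The one-element game

Put $\beta=yB/A$, $\delta=(1-y)B/A$ and $\rho=\beta+\delta$. Then $B=\rho/(1+\rho)$.

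Call $R>0$ *admissible* if the following holds. For every probability vector $q$, and all $a,b^1,\dots,b^k,b'\in\mathcal C$ with $b^j,b'\le a$ and $b^j_j=a_j$, the vector
$$u=a+\beta\sum_jq_jb^j+\delta b'$$
satisfies $\max_iu_i\ge R\langle q,a\rangle$. Note that $\max_iu_i\ge0$, because $u\in\mathcal C$.

**Lemma 6.** If $R$ is admissible and $\nu+yB\le AR$, then a vector $p$ satisfying (2) exists.

*Proof.* Raising $b_j$ to $a_j$ keeps $b$ in $\mathcal C$ and only makes (2) harder, so assume $b_j=a_j$. By convexity, a mixed strategy over triples $(j,b,b')$ is described by $q,b^1,\dots,b^k,b'$ as above. By the minimax theorem, it suffices that $A\max_iu_i\ge(\nu+yB)\langle q,a\rangle$. This is immediate if $\langle q,a\rangle\le0$. Otherwise it follows from admissibility. ∎

**Lemma 7.** The following values are admissible.

1. In the monotone case, $R=1+\beta/k$.
2. For $k=2$, $R=1-\delta/(1+\rho)$.
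3. For $k\ge3$, $R=1+\beta\eta-\delta/(1+2\rho)$, whenever $0\le\eta\le\min\{\frac1k,\frac17,\frac{25}{98}B\}$.

*Proof.* Write $|v|$ for the sum of the entries of $v$. It suffices to find $v\ge0$ with
$$\langle v,u\rangle\ge\langle q,a\rangle\qquad\text{and}\qquad |v|\le1/R.$$
Sort the labels so that $q_1\ge q_2\ge\cdots$, and set $\pi_i=q_i/(1+\beta q_i)$. By Jensen's inequality,
$$|\pi|\le\frac1{1+\beta/k}.\tag{4}$$

**Part 1.** Here $u_i\ge(1+\beta q_i)a_i$, so take $v=\pi$.

**Part 2.** Put $h=(q_1-q_2)/(1+\rho)$ and
$$v_1=q_1(1-\beta h),\qquad v_2=q_2+(\beta q_2+\delta)h.$$
Then $v_2\ge0$ and $v_1-v_2=h\ge0$. So $\langle v,b\rangle\ge hb_1$ for every $b\in\mathcal C$. Using $b^1_1=a_1$ and $b^2_1,b'_1\ge-a_2$ gives $\langle v,u\rangle\ge\langle q,a\rangle$. Also $|v|\le1+\delta/(1+\rho)\le1/R$.

**Part 3.** Suppose first that some $a_l<0$. Then all the vectors $b^j,b'$ are positive outside coordinate $l$. By (4), $\pi$ with coordinate $l$ set to zero works. So assume $a\ge0$.

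We use the following fact. Let $z\ge0$ have largest coordinate $z_i$, and let $b\in\mathcal C$ with $b\le a$. Then
$$\langle z,b\rangle\ge-(2z_i-|z|)_+\,a_l\qquad\text{for every }l\ne i.\tag{5}$$
Indeed, if $b$ has a negative entry, every other entry is at least its absolute value. So $\langle z,b\rangle\ge0$ when $2z_i\le|z|$. Otherwise, remove $2z_i-|z|$ from coordinate $i$, and bound the removed part using $b_i\ge-b_l\ge-a_l$.

*Construction of $v$.* Let $T=\sum_{i\ge3}\pi_i$. Let $\theta$ be the unique solution of $\theta=T+E(\theta)$, where
$$E(\theta)=\beta(1-q_1)(\pi_1-\theta)_++\beta q_1(\pi_2-\theta)_++\delta(\pi_1-\pi_2-\theta)_+.$$
Write $E=E(\theta)$. If $T\ge\pi_1$, then $E=0$. Otherwise $\theta\le\pi_1$.

Obtain $v$ by adding total mass $E$ to $\pi$. Add to coordinate 3 until it reaches $\pi_2$, and then equally to coordinates 2 and 3. The vector $v$ remains sorted, because $v_2\le\max\{\pi_2,(\pi_2+\theta)/2\}$. Its sum is $S=\pi_1+\pi_2+\theta$. Let $\bar a$ be the average of $a$ over the added mass, with $\bar a=a_3$ if $E=0$.

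Apply (5) to $v-\pi_j\mathbf e_j$ and to $v$:
$$\begin{aligned}
\langle v,b^j\rangle&\ge\pi_ja_j-(\pi_1-\theta)_+\bar a\qquad(j\ge2),\\
\langle v,b^1\rangle&\ge\pi_1a_1-(\pi_2-\theta)_+\bar a,\\
\langle v,b'\rangle&\ge-(\pi_1-\pi_2-\theta)_+\bar a.
\end{aligned}$$
For the middle line, either $v_2=\pi_2$ and $\bar a=a_3$, or $v_2=v_3$ and (5) loses nothing. Summing gives
$$\langle v,u\rangle\ge\langle\pi,a\rangle+E\bar a+\beta\sum_jq_j\pi_ja_j-E\bar a=\langle q,a\rangle.$$

*The bound $S\le1/R$.* If $T\ge\pi_1$, this follows from (4). So let $\theta\le\pi_1$, and suppose for contradiction that $RS>1$. Put
$$(x_1,x_2,x_0)=(\pi_1,\pi_2,\theta)/S,\qquad \xi=(2x_1-1)_+,\qquad \xi_0=\frac1{1+2\rho},$$
$$Q=q_1x_1+q_2x_2,\qquad W=Q-(1-q_1)(x_1-x_0)-q_1(x_2-x_0)_+.$$
By definition,
$$E/S=\beta(Q-W)+\delta\xi.\tag{6}$$
We also have $S=|\pi|+E$ and $|\pi|=1-\beta\sum_iq_i\pi_i$. Hence $1/S\ge1+\beta W-\delta\xi$, and so
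$$\beta(\eta-W)>\delta(\xi_0-\xi).\tag{7}$$

The hypothesis on $\eta$ implies $\eta\le\rho\xi_0$. Therefore
$$R=(1+\rho)\xi_0+\beta(\eta+\xi_0)\le(1+\beta)(1+\rho)\xi_0.$$
Since $\pi_1\le1/(1+\beta)$, we get $x_1\le R\pi_1\le(1+\rho)\xi_0$, which gives $\xi\le\xi_0$. By (7), $W<\eta\le1/7$.

The factors $1/(1+\beta q_i)$ are nondecreasing in $i$, and $S\ge|\pi|$. So $q_1\ge x_1$ and $q_1+q_2\ge x_1+x_2$. Consequently,
$$c_1q_1+c_2q_2\ge c_1x_1+c_2x_2\qquad\text{whenever }c_1\ge c_2\ge0.\tag{8}$$

Suppose $x_0\ge x_2$, and put $s=x_0+x_2=1-x_1$. By (8),
$$\begin{aligned}W&=q_1(2x_1-x_0)+q_2x_2-x_1+x_0\\&\ge2x_1^2-x_1+s^2-sx_2+x_2^2\ \ge\ 1-3s+\tfrac{11}4s^2\ \ge\ \tfrac2{11}.\end{aligned}$$
This contradicts $W<1/7$.

Thus $x_0<x_2$. Put $h=x_1-x_2$. By (8),
$$W=q_1(2x_1-x_2)+q_2x_2-x_1+x_0\ge h^2+\tfrac12x_0(1-h+x_0)\ge\tfrac12x_0.$$
So $x_0<2/7$, and $Q\ge x_1^2+x_2^2\ge(1-x_0)^2/2\ge25/98$.

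Next, $q_i\pi_1\le\pi_i$ for all $i$, so $(1-q_1-q_2)\pi_1\le T$. Rewriting $W$ gives
$$W=(q_1-q_2)h+x_0-(1-q_1-q_2)x_1\ge(\theta-T)/S=E/S.$$
With (6), this yields $(1+\beta)W\ge\frac{25}{98}\beta+\delta\xi$.

Finally, $(1+\beta)\eta\le\frac{25}{98}\beta+\delta\xi_0$. This inequality is affine on the segment $\beta+\delta=\rho$, and it holds at both ends by the hypothesis on $\eta$. Subtracting gives $(1+\beta)(\eta-W)\le\delta(\xi_0-\xi)$. Since $\eta>W$, this contradicts (7). ∎

## 5. Proofs of Theorems 1 and 2

### 5.1 Algorithms

By Lemmas 4–7, it remains to choose $A$ so that $\nu+yB\le AR$. Both sides are affine in $y$, so we check only $y=0$ and $y=1$.

**Monotone case.** The conditions are
$$A'\le A,\qquad tA'+(2-1/k)B\le1.$$
Let $\alpha=\min\{1-1/\mathrm e,k/(2k-1)\}$. Set $h=(\mathrm e^t-1)/(\mathrm e-1)$ and $A=1-\alpha+\alpha h$.

First, $A-A'=1-\alpha\mathrm e/(\mathrm e-1)\ge0$. Second, $(2-1/k)B\le1-h$ and $tA'\le t\mathrm e^{t-1}\le h$. The last inequality is equivalent to $t(1-1/\mathrm e)\le1-\mathrm e^{-t}$, which holds by concavity.

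**Non-monotone case, $k=2$.** The conditions are $A'\le A^2$ and $tA'+2B\le1$. Take $A=1/(2-t)$, so $\alpha=1/2$. The first condition is an equality, and the second reduces to $t^2\le t$.

**Non-monotone case, $k\ge3$.** The conditions are
$$A'\le\frac{A}{2-A},\qquad tA'+(2-\eta)B\le1.$$
Let $\alpha=\min\{\alpha_*,k/(2k-1)\}$. This is the ratio in Theorem 2, since $8/15<\alpha_*<7/13$.

Define $z(t)\in[1-\alpha_*,1]$ by $t=2\ln z-z+2$, so that $z'=z/(2-z)$. Set
$$h=\frac{z-1+\alpha_*}{\alpha_*},\qquad A=1-\alpha+\alpha h,\qquad \eta=\Big(2-\frac1\alpha\Big)(1-h)=\frac{2\alpha-1}{\alpha^2}B.$$
The bounds $1/2<\alpha\le k/(2k-1)$ and $\alpha<0.5365$ give the hypothesis on $\eta$ in Lemma 7. Since $A\ge z$ and $A'\le z'$, the first condition holds.

The function $tz=2z\ln z-z^2+2z$ is convex in $z$ and has endpoint values $0$ and $1$. So $tz\le h$. Using $\alpha_*/2\ge2\alpha-1$,
$$tA'\le\frac{tz}{2-z}\le\frac{h}{1+\alpha_*(1-h)}\le h\big(1-(2\alpha-1)(1-h)\big)=1-(2-\eta)B.$$
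This is the second condition.

### 5.2 Hardness

We use the standard **hiding principle**. Draw $f$ from instances with a common optimum value. Suppose a fixed function $\bar f$ satisfies $\Pr[f(s)\ne\bar f(s)]\le2^{-cn}$ for every $s$. Run an algorithm making at most $2^{cn/2}$ queries on $\bar f$. With probability $1-o(1)$, $f$ agrees with $\bar f$ on all its queries and its output. Its expected value on $f$ is therefore at most the feasible maximum of $\bar f$ plus $o(\mathrm{OPT})$.

**The bounds $1-1/\mathrm e$ and $\alpha_*$.** The first is classical [13]. Let $n=Nr$, with $N\ge2\ln(1/\varepsilon)/\varepsilon$, and impose cardinality bound $r$. Choose a random $r$-set $O$.

Let $\psi(v)=\mathrm e^{-v}$ for $v\le\varepsilon$, and $\psi(v)=\mathrm e^{-\varepsilon}(1+\varepsilon-v)$ for $\varepsilon\le v\le1$. With $u=|S|/r$ and $v=|S\cap O|/r$, put
$$g(S)=\min\{1-\varepsilon,\ 1-\mathrm e^{-(u-v)}\psi(v)\}.$$
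The two factors are nonnegative, decreasing, convex functions of $|S\setminus O|$ and $|S\cap O|$. So $g$ is monotone submodular. Also $g(O)=1-\varepsilon$.

If $u\ge\ln(1/\varepsilon)$, then $g(S)=1-\varepsilon$, because $\psi(v)\le\mathrm e^{-v}$. Otherwise $v\le\varepsilon$, except with probability $2^{-\Omega(n)}$. In both cases $g(S)=\min\{1-\varepsilon,1-\mathrm e^{-u}\}$.

For a labeling with label classes $S_1,\dots,S_k$ and a parameter $\sigma\in[0,1]$, define
$$f=(1+\sigma)g(S_1)+\frac{\sigma}{r}\big(|S_2\cup\dots\cup S_k|-|S_1|\big).$$
Label 1 has marginals at least $-\sigma/r$, and all other marginals equal $\sigma/r$. So $f$ is $k$-submodular, with $f(\mathbf 0)=0$ and $\mathrm{OPT}\ge1-2\varepsilon$. By the hiding principle, an algorithm obtains at most
$$\max_{0\le u\le1}\big[(1+\sigma)(1-\mathrm e^{-u})+\sigma(1-2u)\big]+o(1).$$
For $\sigma=0$, the function is monotone and the maximum is $1-1/\mathrm e$. For $\sigma=(1-\alpha_*)/(1+\alpha_*)$, the maximum is at $u=-\ln(1-\alpha_*)=(1+\alpha_*)/2$ and equals $\alpha_*$.

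**The bound $k/(2k-1)$.** This is Chen's theorem [7]. We include a short proof for completeness. Let $k\ge2$ and $c=1-1/k$. For $a,b\ge0$ with $s=1-a-b\ge0$, put
$$D=\max\{1-a/c,\ s\},\qquad H(a,b)=\frac{1+cD^{1+c}}{1+c}-sD^c.$$
Then $\partial_bH=D^c$ and $\partial_aH=sD^{c-1}$, read as $0$ when $D=0$. Both are continuous, nonnegative and nonincreasing in $a$ and $b$. The only nontrivial check is for $D>s$, where
$$\partial_a^2H=D^{c-2}\big(\tfrac{1-c}{c}s-D\big)\le0.$$

Choose a uniformly random full labeling $o$. Let $a$ and $b$ be the fractions of elements carrying a wrong and a correct label, respectively. Then $f=H(\varepsilon+(1-\varepsilon)a,(1-\varepsilon)b)$ is monotone $k$-submodular, and $f(o)\to1$ as $\varepsilon\to0$.

A fixed labeling satisfies $a\ge c(a+b)-(1-c)\varepsilon$, except with probability $2^{-\Omega(n)}$. In that case $D=s$ at the shifted point. The value then depends only on the support size, and is at most $1/(1+c)=k/(2k-1)$. The hiding principle applies.

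**The bound $1/2$.** Ward and Živný [21] proved that beating $1/2$ for unconstrained nonnegative $2$-submodular maximization requires exponentially many queries.

An unconstrained problem is a cardinality-constrained problem with bound $n$. This completes the proofs of Theorems 1 and 2. ∎

## 6. Proof of Theorem 3

Now $k=1$ and $f\ge0$. Call a ratio *hard* if achieving it on partition matroids requires $2^{\Omega(n)}$ queries for infinitely many $n$. Let $\gamma\le1$ be the infimum of the hard ratios. By Lemma 4, it suffices to construct $\gamma$-prices.

Call a smooth function *DR* if all its second partial derivatives are nonpositive.

### 6.1 A summary of constant dimension

Fix a small $\varepsilon$ with $1/\varepsilon$ an integer, and a rational $\delta\in(0,1)$. Let $T$ be the set of multiples of $\varepsilon\delta$ in $(0,1)$.

In Section 6.3 we choose a large integer $U$ and then a small $\eta>0$. Both depend only on $\varepsilon$ and $\delta$. We write $C$ for constants depending only on $\varepsilon,\delta$ and not on $U$, and $C_U$ for constants that may also depend on $U$. Put
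$$\Gamma=U+2+1/\delta,\qquad \delta'=\varepsilon^2/(2\Gamma).$$

An *instance* is a triple $(f,y,O)$, on any ground set, whose quantity $Z$ from (1) is at most $1$. Call $e$ *big* if $y_e\ge\delta$, *small* if $y_e\le\delta'$, and *medium* otherwise. A superscript $s$ restricts a vector to the small elements.

Give each big $e$ a type $\tau\in T$, determined by $y_e$, with $(1-\varepsilon)y_e\le\tau\le y_e$. Put $\kappa_e=(\tau/y_e)\mathbf 1_O(e)$.

Let $\lambda$ be uniform on $[1,1+\varepsilon]$. Independently, let $t$ be the sum of two independent uniform variables on $[0,\varepsilon^2\delta/2]$. For $u\in[0,U]$ and $p,q\in[0,1]^T$, define a random point $X=X(u,p,q)$ by
$$X_e=\begin{cases}(1-\varepsilon)\big((1-\kappa_e)p_\tau+\kappa_eq_\tau\big)+t,&e\text{ big of type }\tau,\\ \big((1-\varepsilon)\lambda u+t\big)y_e,&e\text{ small},\\0,&e\text{ medium}.\end{cases}$$
With $v=(1-\varepsilon)\mathbf 1_O^s$, define
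$$G=\mathbb EF(X),\qquad K=\mathbb E[F(X+v)-F(X)],\qquad h=(G+K)(0,\mathbf 0,\mathbf 1).$$
Both $G$ and $G+K$ are nonnegative DR polynomials in $(u,p,q)$. The integrand of $K$ is at most $1$ and is nonincreasing in every variable.

Let $x^0$ equal $1$ on big elements, $(U+1)y_e$ on small elements, and $0$ elsewhere. Then $X\le x^0$. We record five facts.

**(a)** $F\le\Gamma$ on $[0,x^0+v]$, and $h\le2$. Indeed, subadditivity and concavity give $F(x)\le c+1$ whenever $x\le cy+\mathbf 1_O$ and $c\ge1$.

**(b)** $\langle\nabla F(X),y^s\rangle\ge-\varepsilon$, and hence $\partial_uG\ge-\varepsilon$. To see this, note that $X+\frac{\varepsilon}{2\delta'}y^s$ lies in the cube. Concavity and $F\ge0$ then give $0\le\Gamma+\frac{\varepsilon}{2\delta'}\langle\nabla F(X),y^s\rangle$.

**(c)** $h\ge(1-3\varepsilon)f(O')$, where $O'$ is $O$ without its medium elements. At $(0,\mathbf 0,\mathbf 1)$, the point $X+v$ is at least $1-2\varepsilon$ on $O'$ and at most $\varepsilon$ elsewhere. Starting from $\mathbf 1_{O'}$, apply concavity and $F\ge0$ once downward and once upward.

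**(d)** On the *diagonal* $p=q$, the point $X$ does not depend on $O$. Call a diagonal point *feasible* if $u\le1$ and $p_\tau\le\tau$ for all $\tau$. At such points $X\le y$.

**(e)** The first and second partial derivatives of $G$ are bounded by $C_U$. Indeed, on functions of $X$,
$$\lambda^{-1}\partial_u+\sum_\tau(\partial_{p_\tau}+\partial_{q_\tau})=(1-\varepsilon)\partial_t,\qquad u\,\partial_u=\lambda\,\partial_\lambda.\tag{9}$$
All second partials of $F(X)$ in $(u,p,q)$ have the same sign, so each has magnitude at most $-4\partial_t^2F(X)$. The expectation of this over $t$ is a scaled second difference, which is bounded by (a). Bounded values and second derivatives on the box give bounded first derivatives.

### 6.2 A universal table

Fix a finite rational $\eta$-net $\mathcal N$ of the diagonal that contains an $\eta$-net $\mathcal N_0$ of its feasible part.

We define finitely many *defects* $D_l$ of an instance. Each is bounded in absolute value by $C_U$ and satisfies
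$$D_l\le\langle w_l,\mathbf 1_O-y\rangle.\tag{10}$$
Here $w_l$ depends only on $(f,y)$, has entries $O(nM)$, and can be estimated by sampling marginals.

**First kind.** For each point of $\mathcal N$, each $\tau$ and both signs, take
$$\pm\big((1-\tau)\partial_{q_\tau}G-\tau\,\partial_{p_\tau}G\big).$$
The expression in parentheses equals $(1-\varepsilon)\sum_{e\text{ of type }\tau}(\kappa_e-\tau)\,\mathbb E\,\partial_eF(X)$. Since $\kappa_e-\tau=(\tau/y_e)(\mathbf 1_O(e)-y_e)$, fact (d) gives (10) with equality.

**Second kind.** For each point of $\mathcal N$, take $K-\partial_uG-\varepsilon$. Let $w=(1-\varepsilon)(\mathbb E\nabla F(X))^s$. Concavity gives $K\le\langle w,\mathbf 1_O\rangle$, and (b) gives $\partial_uG\ge\langle w,y\rangle-\varepsilon^2$.

**Third kind.** Take $F(x^0)-F(x^0+v)-\varepsilon$. Number the small elements so that $y_1\ge\dots\ge y_m$, and put $y_{m+1}=0$. Set
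$$x^j=x^0+(1-\varepsilon)\mathbf 1_{\{1,\dots,j\}},\qquad w_j=F(x^j)-F(x^{j-1}),$$
with $w=0$ on the other elements. Diminishing returns give $F(x^0+v)-F(x^0)\ge\langle w,\mathbf 1_O\rangle$. Summation by parts gives
$$\langle w,y\rangle=\sum_{j=1}^m(y_j-y_{j+1})F(x^j)-y_1F(x^0)\ge-\delta'\Gamma\ge-\varepsilon.$$
So (10) holds with the vector $-w$.

**Lemma 8.** For suitable $U$ and $\eta$, there are a distribution $\mu$ on $\mathcal N_0$ and weights $\omega_l\ge0$ such that every instance satisfies
$$\mathbb E_\mu G+\sum_l\omega_lD_l\ \ge\ \gamma h-10\varepsilon.\tag{11}$$

**Theorem 3 follows from the lemma.** All quantities in (11) are bounded independently of the instance. So we may take $\mu$ and $\omega$ rational at a further loss of $\varepsilon$.

The routine draws a point from $\mu$ and returns $x=X$ at that point, together with $w=\sum_l\omega_lw_l$. By (c), (d), (10) and scaling of $f$, we have $x\le y$ and
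$$\mathbb EF(x)\ge\gamma f(O')+\langle w,y-\mathbf 1_O\rangle-O(\varepsilon)Z.$$

To handle medium elements, set $\delta_1=1/2$ and $\delta_{i+1}=\delta'(\delta_i)$. Run the routine with $\delta=\delta_i$ for a uniformly random $i\le1/\varepsilon$. The corresponding medium sets $W_i$ are disjoint. Submodularity and nonnegativity give
$$\sum_i\big(f(O)-f(O\setminus W_i)\big)\le f(O),$$
so $\mathbb Ef(O')\ge(1-\varepsilon)f(O)$.

Estimating $w$ by polynomially many samples adds error at most $\varepsilon M$. After rescaling $\varepsilon$, this is (1) with $\alpha=\gamma$. The tables depend only on $\varepsilon$, so the routine runs in polynomial time.

### 6.3 Proof of Lemma 8

Suppose no pair $(\mu,\omega)$ with $\sum_l\omega_l\le2/\eta$ works. These pairs form a compact convex set, so finitely many instances already exclude all of them. By the minimax theorem, some mixture of these instances satisfies
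$$\max_{\mathcal N_0}G+\frac2\eta\max_l(D_l)_+<\gamma h-10\varepsilon.\tag{12}$$
From now on, $G,K,h,D_l$ denote averages over this mixture. In particular, $0<h\le2$ and every $D_l\le\eta$. We will construct a hard instance with ratio below $\gamma$. Below, $o(1)$ refers to $\eta\to0$ with $U$ fixed, uniformly in the mixture.

**Step 1: properties of the mixture.** By the third defect and $X\le x^0$, the averaged integrand of $K$ lies in $[-2\varepsilon,1]$ for every $t$ and $\lambda$. Its first partials are all nonpositive. Integrating (9) over $t$ and $\lambda$ therefore gives
$$\|\nabla K\|\le C,\qquad |\partial_uK|\le C/u.\tag{13}$$
It is essential that these constants do not depend on $U$.

Put $G_1=G+6\varepsilon u$ and $K_1=K+3\varepsilon$. Then $G_1$ and $G_1+K_1$ are nonnegative and DR. Also $\partial_uG_1\ge0$ and $\varepsilon\le K_1\le2$. For small $\eta$, the other defects, (e) and (13) give, on the whole diagonal,
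$$\big|(1-\tau)\partial_{q_\tau}G_1-\tau\partial_{p_\tau}G_1\big|\le C_U\eta,\qquad K_1\le\partial_uG_1-\varepsilon.\tag{14}$$

**Step 2: flattening near the diagonal.** Put
$$\phi_\tau=(1-\tau)p_\tau+\tau q_\tau,\qquad g(u,\phi)=G_1(u,\phi,\phi),\qquad\sigma=\|q-p\|_2.$$
The difference $R=G_1-g(u,\phi)$ vanishes on the diagonal. By (14) and (e),
$$\|\nabla R\|\le C_U(\sigma+\eta),\qquad|R|\le C_U\sigma(\sigma+\eta).$$

Let $\chi\in[0,1]$ be a fixed smooth step function of $\ln\sigma/\ln\eta$, equal to $0$ for $\sigma\le\eta$ and $1$ for $\sigma\ge\sqrt\eta$. Its derivatives of order $i=1,2$ in $(p,q)$ are $O(\sigma^{-i}/\ln(1/\eta))$. Define
$$\hat G=\chi G_1+(1-\chi)g(u,\phi),\qquad\hat K=G_1+K_1-\hat G.$$

The Hessian of $\hat G$ is a convex combination of two DR Hessians, plus terms of size at most $C_U/\ln(1/\eta)$. So all its entries are at most $o(1)$. Moreover, $\hat G\ge0$ and $\partial_u\hat G\ge0$. The difference $\hat K-K_1=(1-\chi)R$ and its gradient are $o(1)$. In particular, $0\le\hat K\le3$.

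**Step 3: a variable for the hidden small elements.** For each $\tau$, choose a smooth function $j_\tau$ with $j_\tau(0)=0$ and $0\le j_\tau'\le1$. Let its slope be $1$ below $-2\eta$, $\tau$ on $[-\eta,\eta]$, and $0$ above $2\eta$. Put $m_\tau=p_\tau+j_\tau(q_\tau-p_\tau)$.

The vector $m$ is nondecreasing in $p$ and $q$, lies between them, and equals $\phi$ when $\sigma\le\eta$. Also $m\le\min(p,q)+2\eta$ coordinatewise. Since $K_1$ is nonincreasing, (13) and (14) give
$$\hat K(u,p,q)\le K_1(u,m,m)+o(1)\le\partial_ug(u,m)-\varepsilon/2.\tag{15}$$

Choose two more smooth functions on $[0,\infty)$.

- $\rho$ is concave and nondecreasing. It equals $u$ for $u\le U-1$ and is constant for $u\ge U$.
- $\theta$ is nonincreasing. It equals $1$ for $u\le U/4$ and $0$ for $u\ge U/2$, with $\theta'=O(1/U)$ and $\theta''=O(1/U^2)$.

Let $\beta_0\in(0,\varepsilon]$ be sufficiently small, chosen after $\eta$ and the mixture. For $u\ge0$ and $b\in[0,1]$, write $\beta=\min\{b,\beta_0\}$ and define
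$$\Psi_0(u,b,p,q)=\hat G(\rho(u),p,q)+\big[g(\rho(u+\beta),m)-g(\rho(u),m)\big]+(b-\beta)\theta(u)\hat K(u,p,q).$$
The last term is zero for $u\ge U/2$. The function $\Psi_0$ is continuous and nonnegative. For $u\ge U$, it depends only on $(p,q)$.

**Step 4: restoring diminishing returns.** First consider $\partial_b\Psi_0$.

- For $b<\beta_0$, it equals $\rho'(u+b)\,\partial_ug(\rho(u+b),m)$. This is nonnegative and nonincreasing in every variable.
- For $b>\beta_0$, it equals $\theta\hat K$. Its partial derivatives are at most $o(1)$, because $\theta'\hat K\le0$.
- At $b=\beta_0$, it does not jump upward, by (15).

Next consider second derivatives in $(u,p,q)$. Those of the bracket tend uniformly to zero with $\beta_0$.

In the other two terms, first hold $\theta$ fixed. For $u\le U/2$, they form a convex combination of $\hat G$ and $G_1+K_1$. For larger $u$, they equal $\hat G(\rho(u),p,q)$, and $\rho''\partial_u\hat G\le0$. In both ranges, the second derivatives are at most $o(1)$.

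Differentiating $\theta$ adds $(b-\beta)(2\theta'\partial_u\hat K+\theta''\hat K)$ to the $(u,u)$ entry. By (13), this is at most $C/U^2+o(1)$. It also adds at most $C/U+o(1)$ to the entries pairing $u$ with $p_\tau$ or $q_\tau$.

To cancel these errors, put $z=u+b$, let $\bar\phi$ be the average of the $\phi_\tau$, and define
$$\Psi=\Psi_0+J,\qquad J=C'(1-\mathrm e^{-z/U})(2-\bar\phi)+\varepsilon(1-\bar\phi^2).$$
The function $J$ is nonnegative and DR. Let $c>0$ be the smallest coefficient of $\bar\phi$ as a linear function of $(p,q)$. Then:

- Hessian entries of $J$ within $(p,q)$ are at most $-2\varepsilon c^2$;
- for $u\le U$, entries within $(u,b)$ are at most $-C'/(\mathrm e^2U^2)$;
- for $u\le U$, entries between these two groups are at most $-cC'/(\mathrm e^2U)$.

Choose $C'$ large in terms of $\varepsilon$ and $\delta$, then $U\ge2C'/\varepsilon$, and then $\eta$ small. Every partial derivative of $\Psi$, taken one-sided at $b=\beta_0$, is now nonincreasing in every variable. Also $\Psi\ge0$, and $J\le2\varepsilon$ when $z\le1$.

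**Step 5: the hard instance.** Let $r$ be large, with every $\tau r$ an integer. Take disjoint classes $V_\tau$ of size $r$, and a class $V_0$ of size $Nr$, where $N=\lceil2(U+1)/\beta_0\rceil$. Choose uniformly random subsets $O_\tau\subseteq V_\tau$ of size $\tau r$ and $O_0\subseteq V_0$ of size $r$.

Define $f^*(S)=\Psi(u,b,p,q)$, where
$$u=\frac{|S\cap (V_0\setminus O_0)|}{r},\quad b=\frac{|S\cap O_0|}{r},\quad p_\tau=\frac{|S\cap (V_\tau\setminus O_\tau)|}{(1-\tau)r},\quad q_\tau=\frac{|S\cap O_\tau|}{\tau r}.$$
By Step 4, $f^*$ is nonnegative and submodular.

The quantities $z=|S\cap V_0|/r$ and $\phi_\tau=|S\cap V_\tau|/r$ do not depend on the hidden sets. Impose the partition matroid given by $z\le1$ and $\phi_\tau\le\tau$. The union of the hidden sets is feasible. Its value is at least
$$(\hat G+(1-\beta_0)\hat K)(0,\mathbf 0,\mathbf 1)\ge h+3\varepsilon-3\beta_0\ge h.$$

Fix any $S$. By hypergeometric tail bounds, with probability $1-2^{-\Omega(n)}$ we have $\sigma\le\eta$ and either $b\le\beta_0$ or $z\ge U+1$. In both cases,
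$$f^*(S)=g(\rho(z),\phi)+J,$$
which does not depend on the hidden sets.

For feasible $S$, this value is at most $\max_{\mathcal N_0}G+9\varepsilon$. By (12), it is less than $\gamma h-\varepsilon$. Since $h\le2$, the hiding principle shows that the ratio $\gamma-\varepsilon/3$ is hard. This contradicts the definition of $\gamma$, proving Lemma 8 and Theorem 3. ∎

## References

1. V. Aggarwal. Geometry-dependent approximation for non-monotone $k$-submodular maximization. arXiv:2610.04049.
2. V. Aggarwal, D. Du. A $(2\sqrt3-3)$-approximation for online and offline non-monotone DR-submodular maximization. arXiv:2610.21072.
3. V. Aggarwal, Y. Lu. Geometry-dependent online and offline approximation for non-monotone DR-submodular maximization. arXiv:2610.00545.
4. N. Buchbinder, M. Feldman. Constrained submodular maximization via new bounds for DR-submodular functions. STOC 2024.
5. G. Calinescu, C. Chekuri, M. Pál, J. Vondrák. Maximizing a monotone submodular function subject to a matroid constraint. SIAM J. Comput., 2011.
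6. C. Chekuri, J. Vondrák, R. Zenklusen. Dependent randomized rounding via exchange properties of combinatorial structures. FOCS 2010.
7. S. Chen. A tight oracle threshold for $k$-submodular maximization. arXiv:2610.26677.
8. S. Chen, S. Chen, S. Gao, Z. Jiang, C. Wang, W. Yang. Beyond 1/3-approximation: random greedy for constrained $k$-submodular maximization. arXiv:2609.15677.
9. S. Chen, S. Gao, Z. Jiang, W. Yang. A combinatorial $(1/2-\varepsilon)$-approximation for $k$-submodular maximization under multiple knapsacks. arXiv:2610.24505.
10. M. Feldman, A. Kuhnle. Stronger hardness for submodular maximization subject to a matroid constraint. arXiv:2610.07387.
11. S. Iwata, S. Tanigawa, Y. Yoshida. Improved approximation algorithms for $k$-submodular function maximization. SODA 2016.
12. A. Kulik, H. Shachnai, T. Tamir. Approximations for monotone and nonmonotone submodular maximization with knapsack constraints. Math. Oper. Res., 2013.
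13. G. Nemhauser, L. Wolsey. Best algorithms for approximating the maximum of a submodular set function. Math. Oper. Res., 1978.
14. N. Ohsaka, Y. Yoshida. Monotone $k$-submodular function maximization with size constraints. NeurIPS 2015.
15. M. Pedramfar, V. Aggarwal. From linear to linearizable optimization. arXiv:2405.00065.
16. P. Raghavendra. Optimal algorithms and inapproximability results for every CSP? STOC 2008.
17. S. Sakaue. On maximizing a monotone $k$-submodular function subject to a matroid constraint. Discrete Optim., 2017.
18. J. Vondrák. Symmetry and approximability of submodular maximization problems. SIAM J. Comput., 2013.
19. C. Wang. A 1/2-approximation for budgeted $k$-submodular maximization. arXiv:2507.12875.
20. Z. Wang, Y. Wang, W. Yang. An analytic 0.48-approximation for non-monotone $k$-submodular maximization under a matroid constraint. arXiv:2610.20140.
21. J. Ward, S. Živný. Maximizing $k$-submodular functions and beyond. ACM Trans. Algorithms, 2016.
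22. H. Zhou, L. Huang, B. Wang. Improved approximation algorithms for $k$-submodular maximization via multilinear extension. ICLR 2025.
23. M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. ICML 2003.
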